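\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\free}[1]{\mathcal{F}({#1})}
\newcommand{\Lipz}[1]{\Lip_0({#1})}
\newcommand{\n}[1]{\left\|{#1}\right\|}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}
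\DeclareMathOperator{\intr}{int}
\DeclareMathOperator*{\av}{av}

\allowdisplaybreaks

\begin{document}
\title[Lipschitz-free spaces over sets of positive measure]{Lipschitz-free spaces over subsets of $\R^N$ of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lipschitz-free space $\free{M}$ over a closed set $M\subseteq\R^N$ is linearly isomorphic to $\free{\R^N}$ if and only if $M$ has positive Lebesgue measure. In particular, $\free{\R^N}$ is isomorphic to the free space over a Cantor subset of $\R^N$. Kaufmann had obtained the isomorphism for sets with non-empty interior. Our construction also shows that the Banach space $\free{\R^N}$ is primary, and that every subset of $\R^N$ of positive measure can be mapped onto a ball by a Lipschitz map.
\end{abstract}

\subjclass[2020]{Primary 46B03, 46B20; Secondary 26B35, 28A75}
\maketitle

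\section{Introduction and main results}\label{s:intro}

Let $M$ be a metric space with a base point. The real Lipschitz functions on $M$ that vanish at the base point form a Banach space $\Lipz{M}$, normed by the Lipschitz constant $\Lip(f)$. The point evaluations span a predual $\free{M}$ of this space, called the \emph{Lipschitz-free space} over $M$. A bounded operator between two spaces of Lipschitz functions is a dual operator precisely when it respects pointwise convergence of bounded nets. The choice of base point is immaterial, and we let operators and functionals on $\Lipz{M}$ act on all Lipschitz functions by sending constants to $0$. We refer to \cite{gk,w} for the basic theory.

We are concerned with closed subsets $M$ of $\R^N$. On the line their free spaces are completely understood. We have $\free{\R}=L_1$ and, by a result of Godard \cite{g}, $\free{M}$ is isomorphic to $L_1$ if $M$ has positive measure, and to $\ell_1$ if $M$ is infinite and null. The proof rests on the fact that a derivative can be multiplied by any bounded function and integrated again. Gradients in $\R^N$, $N\geq2$, do not allow this, and indeed $\free{\R^2}$ does not embed in $L_1$ \cite{ns}.

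Two general facts are available in all dimensions. First, there is a dual linear extension operator from $\Lipz{M}$ to $\Lipz{\R^N}$, so $\free{M}$ is complemented in $\free{\R^N}$ \cite{ln,lp}. Second, Kaufmann \cite{k} proved that $\free{\R^N}$ is isomorphic to its own countable $\ell_1$-sum, and deduced that $\free{M}$ is isomorphic to $\free{\R^N}$ whenever $M$ has non-empty interior. Perneck\'a and Smith \cite{ps} transferred the metric approximation property from $\free{\R^N}$ to $\free{M}$ for compact sets $M$ that have neighbourhoods which can be pushed into $M$ by almost contractive maps close to the identity. Both \cite{k} and \cite{ps} use a copy of a piece of $\R^N$ inside $M$. A set of positive measure need not contain even an arc.

Whether positive measure suffices in Kaufmann's theorem has remained open; see the recent paper of Aliaga \cite{a}. The strongest results so far, described there, concern non-porous sets. For these, $\Lipz{M}$ is isomorphic to $\Lipz{\R^N}$, and $\free{M}$ contains a complemented copy of $\free{\mathbb{Z}^N}$. Non-porosity cannot give an isomorphism of the preduals, as the example $M=\mathbb{Z}^N$ shows. Our main result settles the question and identifies all the sets for which Kaufmann's conclusion holds.

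\begin{thm}\label{thm:main}
For a non-empty closed set $M\subseteq\R^N$, the following are equivalent.
\begin{enumerate}
\item $M$ has positive Lebesgue measure.
\item $\free{M}$ is isomorphic to $\free{\R^N}$.
\item $\free{M}$ has a subspace isomorphic to $\free{\R^N}$.
\end{enumerate}
\end{thm}

A Banach space $X$ is \emph{primary} if, whenever $X=Y\oplus Z$, one of $Y$ and $Z$ is isomorphic to $X$. Enflo proved that $L_1$ is primary (see \cite{es}). Our method extends this to all dimensions.

\begin{thm}\label{thm:primary}
If $T$ is a bounded operator on $\free{\R^N}$, then the identity of $\free{\R^N}$ factors through $T$ or through $I-T$. Consequently, $\free{\R^N}$ is primary.
\end{thm}

As the case $N=1$ is covered by \cite{es,g}, we assume from now on that $N\geq2$. We use the Euclidean norm and write $\B$ for the closed unit ball. The implication (1)$\Rightarrow$(2) of Theorem \ref{thm:main}, which is the substantial one, and Theorem \ref{thm:primary} both come from the next statement. It says that a Lipschitz function on $\B$ can be stored linearly in the values of a gradient on any set of positive measure.

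\begin{thm}\label{thm:store}
There is a constant $C_0$, depending only on $N$, with the following property. Let $O\subseteq\R^N$ be open, let $A\subseteq O$ be a measurable set of positive measure, and let $\delta>0$. Then there are dual operators
\[
U:\Lipz{\B}\longrightarrow\Lipz{\R^N}\quad\text{and}\quad V:\Lipz{\R^N}\longrightarrow\Lipz{\B}
\]
such that $\n{U}\leq C_0$, $\n{VU-I}\leq\delta$, every $Ug$ has compact support in $O$, and
\begin{equation}\label{eq:store}
\Lip(Vf)\;\leq\;2\n{\nabla f}_{L_\infty(A)}+\delta\Lip(f),\qquad f\in\Lipz{\R^N}.
\end{equation}
\end{thm}

The operator $U$ is built from compositions with Lipschitz maps, and this has a geometric consequence.

\begin{cor}\label{cor:onto}
Every measurable subset of $\R^N$ of positive measure can be mapped onto $\B$ by a Lipschitz map.
\end{cor}

This answers a question of Laczkovich. The planar case is due to Preiss (see \cite{acp,m}). We are not aware of a published proof for $N\geq3$.

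Theorem \ref{thm:store} and Corollary \ref{cor:onto} are proved in Section \ref{s:store}, using the lemmas of Section \ref{s:prep}. Theorems \ref{thm:main} and \ref{thm:primary} are deduced in Section \ref{s:main}. The operator $V$ averages over the fibres of a many-to-one map, as in Milutin's lemma for spaces of continuous functions (see \cite{p}).

The geometric input is Proposition \ref{p:cover}, which describes sets of small measure. It is a quantitative relative of the covering theorem for planar null sets of Alberti, Cs\"ornyei and Preiss \cite{acp}, and of results in higher dimensions announced by Cs\"ornyei and Jones. In its dual form it is close to the theorem of De Philippis and Rindler \cite{dr} and to the vanishing mass theorem of Gennaioli and Rindler \cite{gr}. We make no claim of priority for its statement. We need explicit constants, so we give a full proof, which uses the heat flow monotonicity method of Bennett, Carbery and Tao \cite{bct}.

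We do not know whether Theorem \ref{thm:main} has an analogue for subsets of Carnot groups.

\section{Sets of small measure}\label{s:small}

The letter $C$ denotes positive constants that depend only on $N$ and may change from line to line. We write $|\cdot|$ for the Euclidean norm, the operator norm and Lebesgue measure. The open ball with centre $x$ and radius $t\geq0$ is $B(x,t)$, and $\av$ is the average over a finite set. When a unit vector $e$ is understood, $v'=v-(v\cdot e)e$ is the component of $v$ orthogonal to $e$.

Fix $\eta\in(0,\frac12]$ and unit vectors $e_1,\dots,e_m$, $m\leq C\eta^{1-N}$, such that every unit vector is within $\eta/4$ of one of them.

\begin{defn}
Let $e$ be a unit vector. A function $\omega:\R^N\to\R$ is \emph{$e$-monotone} if $\omega(z+v)\geq\omega(z)$ whenever $v\cdot e\geq\eta|v'|$. We denote by $\cK(e,\sigma)$ the set of $e$-monotone functions $\omega:\R^N\to[0,\sigma]$ such that $\omega(z+te)\leq\omega(z)+t$ for all $z$ and all $t\geq0$.
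\end{defn}

A $C^1$ function with $|(\nabla\omega)'|\leq\eta\,\partial_e\omega$ is $e$-monotone. Members of $\cK(e,\sigma)$ are $\eta$-Lipschitz in directions orthogonal to $e$. Thus $\cK(e,\sigma)$ is a compact convex set for the topology of locally uniform convergence.

\begin{prop}\label{p:cover}
Let $\sigma\in(0,\frac12]$ and let $E\subseteq\B$ be compact, with $|E|\leq\sigma^{C\eta^{-N-1}}$, where $C$ is sufficiently large. Then there are $\omega_i\in\cK(e_i,\sigma)$, $1\leq i\leq m$, such that $\sum_i\partial_{e_i}\omega_i\geq1$ almost everywhere in a neighbourhood of $E$.
\end{prop}

\begin{proof}
It suffices to find $e_i$-monotone $C^1$ functions $\omega_i:\R^N\to[0,\sigma]$ with $\sum_i\partial_{e_i}\omega_i>1$ on $E$. Indeed, $\tilde\omega_i(z)=\inf_{t\geq0}(\omega_i(z-te_i)+t)$ then belongs to $\cK(e_i,\sigma)$, and $\partial_{e_i}\tilde\omega_i\geq\min\{1,\partial_{e_i}\omega_i\}$ almost everywhere.

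Suppose that there are no such functions. By separation in $C(E)$, there is a probability measure $\mu$ on $E$ such that
\begin{equation}\label{eq:sep}
\int\partial_{e_i}\omega\,d\mu\;\leq\;1
\end{equation}
for every $i$ and every $e_i$-monotone $C^1$ function $\omega:\R^N\to[0,\sigma]$.

We first complete each measure $e_i\mu$ to a divergence-free one. Fix $e=e_i$, let $u(s)=\frac12\exp(-|s|)$, and define a sublinear functional on $C_c(\R^N;\R^N)$ by
\[
q(Y)\;=\;\sigma^{-1}\sup_z\frac{(\eta^{-1}|Y(z)'|-Y(z)\cdot e)_+}{u(z\cdot e)}.
\]
If $\phi\in C^1_c(\R^N)$ and $b>\sigma q(\nabla\phi)$, then $\omega(z)=\phi(z)+b\int_{-\infty}^{z\cdot e}u$ is $e$-monotone and takes values in $[0,b]$. Since $\partial_e\phi\leq\partial_e\omega$, (\ref{eq:sep}) gives $\int\partial_e\phi\,d\mu\leq q(\nabla\phi)$. By the Hahn--Banach theorem, there is an $\R^N$-valued Radon measure $\nu_i$ such that $-\int Y\cdot d\nu_i\leq q(Y)$ for all $Y$, and $e\mu+\nu_i$ is divergence-free. Testing with $Y=h(e+v')$ and $Y=-hu(z\cdot e)e$, where $h\in C_c(\R^N)$ and $0\leq h\leq1$, we obtain
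\begin{equation}\label{eq:cone}
(e+v')\cdot\nu_i\geq0\ \text{ whenever }|v'|\leq\eta,\qquad\text{and}\qquad\int u(z\cdot e)\,d(e\cdot\nu_i)\leq\sigma^{-1}.
\end{equation}

Let $G_t$ be the heat kernel. By (\ref{eq:cone}), $X_i(\cdot,t)=G_t*(e_i\mu+\nu_i)$ is a well-defined divergence-free solution of the heat equation, and $b_i=e_i\cdot X_i$ satisfies
\[
b_i\geq G_t*\mu>0,\qquad|X_i'|\leq b_i/\eta,\qquad b_i(0,1)\leq C/\sigma.
\]
For each $i$, consider the $2(N-1)$ functions $(e_i\pm\frac{\eta}{2}f)\cdot X_i$, where $f$ runs through an orthonormal basis of $e_i^\perp$. List them as $a_s$, $s\in\Sigma_i$, and let $\Sigma$ be the disjoint union of the $\Sigma_i$. For $s\in\Sigma_i$ we have $\frac12b_i\leq a_s\leq\frac32b_i$, and $X_i=\sum_{s\in\Sigma_i}a_sv_s$ for constant vectors with $|v_s|\leq C/\eta$.

Put $g_s=\nabla\log a_s$ and $\bar g=\av_{s\in\Sigma}g_s$. At a given point, choose $i$ such that $|\bar g-|\bar g|e_i|\leq\frac\eta4|\bar g|$. The equation $\operatorname{div}X_i=0$ reads $\sum_{s\in\Sigma_i}a_sv_s\cdot g_s=0$, and so
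\[
\tfrac12b_i|\bar g|\;\leq\;X_i\cdot\bar g\;=\;\sum_{s\in\Sigma_i}a_sv_s\cdot(\bar g-g_s)\;\leq\;C\eta^{-1}b_i\max_{s}|g_s-\bar g|.
\]
As $\Sigma$ has at most $C\eta^{1-N}$ elements, it follows that $(p-1)|\bar g|^2\leq\av_s|g_s-\bar g|^2$, where $p=1+\eta^{N+1}/C\leq2$. Let $F=\exp(p\av_s\log a_s)$. Because $(\partial_t-\Delta)\log a_s=|g_s|^2$,
\[
(\partial_t-\Delta)F\;=\;pF\Big(\av_s|g_s-\bar g|^2-(p-1)|\bar g|^2\Big)\;\geq\;0.
\]
By the maximum principle, a positive supersolution dominates the heat evolution of its earlier values. Hence, for $0<t\leq\frac12$,
\[
\int G_{1-t}\,(\tfrac12G_t*\mu)^p\;\leq\;\int G_{1-t}\,F(\cdot,t)\;\leq\;F(0,1)\;\leq\;(C/\sigma)^p.
\]
Letting $t\to0$, we see that $\mu$ has a density of $L_p$-norm at most $C/\sigma$. Therefore $1=\mu(E)\leq C\sigma^{-1}|E|^{1-1/p}$, contrary to the assumption on $|E|$.
\end{proof}

Given a small monotone function, we can flatten the coordinate $z\cdot e$ wherever that function grows quickly, at any scale.

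\begin{lem}\label{l:flat}
To every continuous $e$-monotone $\omega:\R^N\to[-\sigma,\sigma]$ we can assign a function $\tau:\R^N\to\R$, continuously for locally uniform convergence, such that
\begin{enumerate}
\item $|\tau(z)-z\cdot e|\leq2\sigma$ for all $z$;
\item $\tau$ is Lipschitz, with $0\leq\partial_e\tau\leq1$ and $|(\nabla\tau)'|\leq2\eta$;
\item $\tau$ is constant on every segment $[z,z+te]$, $t>0$, for which $\omega(z+te)-\omega(z)>t$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s(z)=z\cdot e-\omega(z)$ and
\begin{align*}
\tau^-(z)&=\sup_{t\geq0}s(z-te), & \tau^+(z)&=\inf_{t\geq0}s(z+te),\\
\tilde s(z)&=\tau^-(z)+\tau^+(z)-z\cdot e, & \tau(z)&=\sup_{t\geq0}\tilde s(z-te).
\end{align*}
Then (1) is clear. Only $t\leq4\sigma$ matters in these formulae, which gives the continuous dependence. We have $s(z+te)\leq s(z)+t$ for $t\geq0$, and
\[
s(z+v'-\eta|v'|e)\geq s(z)-\eta|v'|,\qquad s(z+v'+\eta|v'|e)\leq s(z)+\eta|v'|.
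\]
Thus $0\leq\partial_e\tau^\pm\leq1$ and $|(\nabla\tau^\pm)'|\leq\eta$, and (2) follows. In the situation of (3), $s(z+te)<s(z)$. So each point $y$ of the segment satisfies $s(y)<s(z)$ or $s(y)>s(z+te)$. Accordingly, $\tau^-$ or $\tau^+$ is constant on the line near $y$. Hence $\tilde s$ is non-increasing along the segment, and $\tau$ is constant there.
\end{proof}

\section{Preparatory lemmas}\label{s:prep}

We describe the plan. Near a density point, the complement of $A$ is a set $H$ of small measure. Suppose that we keep $n$ slightly translated copies of a function, and recover it by averaging. At most points $x$, only a small proportion of the copies of $x$ fall in $H$. The exceptional set has measure exponentially small in $n$ (Lemma \ref{l:random}), but in general it cannot be made empty. Near that set we double the number of copies and start again. Lemma \ref{l:cube} makes two copies of a cube inside itself, with almost no distortion on a prescribed thin set. Lemma \ref{l:double} arranges that, at any given point, only a small proportion of the copies suffer the distortion that occurs elsewhere.

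In this section $J$ is an odd integer, sufficiently large in terms of $N$. We put
\[
\eta=J^{-2}\quad\text{and}\quad\kappa=J^{-4N},\quad\text{so that}\quad m\leq CJ^{2N-2}.
\]
We often use the following fact. If countably many $K$-Lipschitz maps of $\R^N$, $K\geq1$, equal the identity outside pairwise disjoint open sets, then they glue to a $K$-Lipschitz map.

A \emph{gauge} is a $1$-Lipschitz function $r:\R^N\to[0,1]$ such that $W=\{r>0\}$ is bounded. A measurable set $E\subseteq W$ is \emph{$\ep$-sparse} for $r$ if
\[
|E\cap B(x,\tfrac12r(x))|\;\leq\;\ep r(x)^N,\qquad x\in W.
\]
Given $r$, choose a maximal set of points $c\in W$ for which the balls $B(c,r(c)/300)$ are disjoint. Let $\cP$ be the family of closed balls $P$ with these centres $c_P$ and radii $r_P=r(c_P)/100$. It covers $W$, the function $r$ lies between $90r_P$ and $110r_P$ on the doubled ball $2P$, and each ball $B(x,\frac12r(x))$ meets at most $C$ of the $2P$. For $t=(t_P)\in\B^{\cP}$ define
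\begin{equation}\label{eq:zeta}
\zeta_t(x)\;=\;x+J^{-1}\sum_{P\in\cP}(2r_P-|x-c_P|)_+\,t_P.
\end{equation}
Then $\Lip(\zeta_t-\id)\leq C/J$ and $|\zeta_t(x)-x|\leq Cr(x)/J$. In particular, $\zeta_t$ is a bi-Lipschitz homeomorphism of $\R^N$.

\begin{lem}\label{l:random}
Let $r$ be a gauge. Let $\cJ$ and $\cA$ be finite sets with $\#\cJ\geq J^{12N}$ and $\#\cA\leq J^{4N}$, and let $j\mapsto a(j)$ be a map from $\cJ$ to $\cA$, all of whose fibres have at least $\#\cJ/(2\#\cA)$ elements. Let $H_j$, $j\in\cJ$, be compact sets with $\av_j\ind{H_j}\leq\alpha$ on $W\setminus Z$, where $Z$ is $J^{-N-1}$-sparse.

Then there are maps $\zeta_j$, $j\in\cJ$, of the form $(\ref{eq:zeta})$, and a relatively closed $\exp(-J^{6N})$-sparse set $E\subseteq W$, such that
\[
\av_{j\in\cJ}\ind{H_j}(\zeta_j(x_{a(j)}))\;\leq\;\alpha+C/J
\]
whenever $x\in W$ and the points $x_a\in W\setminus E$, $a\in\cA$, satisfy $|x_a-x|\leq J^{-2}r(x)$.
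\end{lem}

\begin{proof}
Let the $t_P$ be independent and uniformly distributed in $\B$, and let $h_j(x)$ be the probability that $\zeta_t(x)\in H_j$. Fix $P\ni x$. Conditionally on the other coordinates of $t$, the point $\zeta_t(x)$ is uniformly distributed in a ball of radius at least $r_P/J$ inside $B(x,\frac12r(x))$. Thus $\av_jh_j(x)\leq\alpha+C/J$. If $x$ is replaced by $y$, the centre and radius of this ball change by at most $2|x-y|$. Hence $h_j$ is continuous on $W$, and $|h_j(x)-h_j(y)|\leq C/J$ when $|x-y|\leq J^{-2}r(x)$.

Take independent copies $\zeta_j$ of $\zeta_t$, and let $E$ be the set of $x\in W$ such that
\[
\av_{j\,:\,a(j)=a}\big(\ind{H_j}(\zeta_j(x))-h_j(x)\big)\;\geq\;1/J\quad\text{for some }a\in\cA.
\]
This set is closed in $W$, and the required inequality holds. By Hoeffding's inequality, the expectation of $|E\cap P|$ is at most $J^{4N}\exp(-J^{8N-2})|P|$ for every $P$.

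We must control all $P$ at once. Group the random vectors into blocks, one for each member of $\cP$. Each variable $|E\cap P|$ depends on at most $C_1$ blocks, and each block affects at most $C_1$ variables, where $C_1$ depends only on $N$. Fix the blocks one at a time. By Markov's inequality, we can do this so that at each step no conditional expectation of an affected variable grows by more than the factor $2C_1$. In the end, each $|E\cap P|$ is at most $(2C_1)^{C_1}$ times its expectation, so $E$ is $\exp(-J^{6N})$-sparse.
\end{proof}

Next we double a cube. Let $Q$ be a closed cube of side $\ell$, put $w=\ell/J^2$, and fix an \emph{offset} $o\in\{0,\dots,J-1\}$. Let $p^-$ be the continuous $w$-periodic function that equals $-\frac34t$ on $[0,w-w/J]$ and is affine on $[w-w/J,w]$. Let $p^+=p^-+\frac12w$. Given a unit vector $e$ and a function $\tau$ as in Lemma \ref{l:flat}, with $\sigma=w/40$, set
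\begin{equation}\label{eq:psi}
\psi^\pm(x)=x+\chi(x)\,p^\pm\big(\tau(x)-ow/J\big)\,e,\qquad\chi(x)=\min\{1,J\ell^{-1}\dist(x,\R^N\setminus Q)\}.
\end{equation}
Define the open sets
\[
I_o=\frac{ow}{J}+\Big(0,w-\frac wJ\Big)+w\mathbb{Z}\quad\text{and}\quad Q^*=\{x\in Q:\ \dist(x,\partial Q)>\ell/J,\ \tau(x)\in I_o\}.
\]

\begin{lem}\label{l:cube}
The maps $\psi^\pm$ are homeomorphisms of $\R^N$ that equal the identity outside $\intr(Q)$, with $\Lip(\psi^\pm)\leq2J$ and $\Lip((\psi^\pm)^{-1})\leq C$. At almost every point where $\partial_e\tau=0$, we have $|D\psi^\pm-I|\leq3/J$. The sets $\psi^+(Q^*)$ and $\psi^-(Q^*)$ are disjoint. There is a $C$-Lipschitz map $\pi:\R^N\to\R^N$, equal to the identity outside $\intr(Q)$, such that $\pi\circ\psi^+=\pi\circ\psi^-=\id$ on $Q^*$.
\end{lem}

\begin{proof}
Write $\psi^\pm(x)=x+u(x)e$. We have $|p^\pm|\leq w$ and $w|\nabla\chi|\leq1/J$, and the slopes of $p^\pm$ lie in $[-\frac34,J-1]$. Hence $-\frac45\leq\partial_eu\leq J$ and $|(\nabla u)'|\leq3/J$, while $|\nabla u|\leq3/J$ where $\partial_e\tau=0$. This proves the first two assertions.

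If $x\in Q^*$ then $\chi(x)=1$ and $|\tau(x)-x\cdot e|\leq w/20$. So, modulo $w$, the number $\psi^-(x)\cdot e-ow/J$ is within $w/20$ of $[0,\frac14w]$, and $\psi^+(x)\cdot e-ow/J$ is within $w/20$ of $[\frac12w,\frac34w]$. The sets $\psi^\pm(Q^*)$ are therefore at distance at least $w/10$ from each other. Let $\pi=(\psi^\pm)^{-1}$ on $\psi^\pm(Q^*)\cup(\R^N\setminus\intr(Q))$. This map is $C$-Lipschitz on each of these two sets and moves points by at most $w$, so it is $C$-Lipschitz on their union. Extend it by Kirszbraun's theorem.
\end{proof}

The last lemma is the central one. Doubling moves the exceptional set, so the set near which we must double depends on how we double. We resolve this by a fixed point argument.

\begin{lem}\label{l:double}
There is a set $\cA$, depending only on $J$ and $N$, with $\#\cA\leq J^{4N}$, for which the following holds. Let $r$ be a gauge and let $E\subseteq W$ be relatively closed and $\exp(-J^{6N})$-sparse. Then there are a gauge $\hat r\leq\kappa r$, a set $\hat Z\subseteq\{\hat r>0\}$ that is $J^{-2N}$-sparse for $\hat r$ and, for each $a\in\cA$, a family $\cQ_a$ of closed cubes with disjoint interiors, an open subset $G_a$ of the union of these interiors, and maps $\psi_a^+,\psi_a^-,\pi_a:\R^N\to\R^N$, with these properties.
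\begin{enumerate}
\item If $x\in Q\in\cQ_a$, then $\diam(Q)\leq\kappa r(x)$. The $\psi_a^\pm$ are bi-Lipschitz homeomorphisms preserving each cube of $\cQ_a$, and $\pi_a$ is $C$-Lipschitz. All three maps equal the identity outside the interiors of the cubes.
\item The sets $\psi_a^+(G_a)$ and $\psi_a^-(G_a)$ are disjoint. On $G_a$ we have $\pi_a\circ\psi_a^\pm=\id$, and $|D\psi_a^\pm-I|\leq3/J$ almost everywhere.
\item $(\psi_a^\pm)^{-1}(E)\subseteq\hat Z$.
\item Call $a$ \emph{good at $x$} if either $\{x\}\cup B(x,\hat r(x))\subseteq G_a$, or $\hat r(x)=0$ and $x$ lies in no cube of $\cQ_a$. Then, for almost every $x$,
\[
\frac1{\#\cA}\sum_{a\text{ not good at }x}\big(1+|D\psi_a^\pm(x)|\big)\;\leq\;\frac CJ.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $L=mJ^2$ and $\theta_l=\kappa^{L+2-l}$ for $1\leq l\leq L+1$. For $0\leq g<J$, let $\mathcal{D}_g$ be the system of closed dyadic cubes translated by $(g/J,\dots,g/J)$. The set $\cA$ consists of the triples $(l,g,o)$ with $1\leq l\leq L$ and $0\leq g,o<J$. It has $mJ^4\leq J^{4N}$ elements.

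\emph{Step 1: the parameters.} A \emph{label} is a pair $\lambda=(P,i)$, where $P\in\cP$ and $1\leq i\leq m$. Consider the compact convex metrizable set
\[
\cK=\prod_{P\in\cP}\cK_P,\quad\text{where}\quad\cK_P=\prod_{i=1}^m\cK(e_i,\kappa^{L+2}r_P).
\]
Let $\omega=(\omega_\lambda)\in\cK$, and write $\osc_\lambda(z,t)$ for the oscillation of $\omega_\lambda$ on $B(z,t)$. For $\lambda=(P,i)$ and $1\leq l\leq L+1$, define
\[
\rho_{\lambda,l}(x)=\sup_{z\in P,\ t>0}\Big(\min\big\{t,\ \theta_l^{-1}\osc_\lambda(z,t)-t\big\}-|x-z|\Big)_+,\qquad\rho_l=\max_\lambda\rho_{\lambda,l}.
\]
Only radii $t<\kappa r_P$ contribute. So $\rho_{\lambda,l}$ vanishes outside $2P$, and $\rho_l\leq\kappa r$. These functions are $1$-Lipschitz in $x$, continuous in $\omega$ and non-increasing in $l$. Directly from the definition,
\begin{equation}\label{eq:light}
\osc_\lambda(z,t)<2\theta_lt\quad\text{whenever $z\in P$ and $t-|x-z|>\rho_{\lambda,l}(x)$ for some $x$.}
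\end{equation}

Let $l\leq L$. A cube $Q\in\bigcup_g\mathcal{D}_g$, with centre $c_Q$, and a label $\lambda=(P,i)$ form an \emph{$l$-admissible pair} if
\begin{equation}\label{eq:adm}
10\diam(Q)\leq\rho_l\leq22\diam(Q)\ \text{ on }Q,\quad\text{and}\quad\rho_{\lambda,l}(c_Q)=\rho_l(c_Q).
\end{equation}
This is a closed condition on $\omega$. Let $\ell$ and $w$ be associated with $Q$ as before. Truncate $8\theta_{l+1}^{-1}(\omega_\lambda-\omega_\lambda(c_Q))$ at $\pm w/40$ and apply Lemma \ref{l:flat}, with $e=e_i$, to obtain $\tau$. Formula (\ref{eq:psi}) then gives maps $\psi^\pm_{Q,\lambda,l,o}$, which depend continuously on $\omega$. We claim that, for an $l$-admissible pair,
\begin{equation}\label{eq:thin}
x\in Q\ \text{ and }\ \rho_{\lambda,l+1}(x)>0\quad\Longrightarrow\quad\partial_e\tau(x)=0\ \text{ and }\ \rho_{\lambda,l+1}(x)\leq C\kappa\ell.
\end{equation}

Let $d=\diam(Q)$. Any pair $(z,t)$ that contributes positively to $\rho_{\lambda,l+1}(x)$ satisfies $|x-z|<t$ and $\osc_\lambda(z,t)>\theta_{l+1}t$. The conclusion of (\ref{eq:light}) then fails for the radius $t/(2\kappa)$. Hence $t/(2\kappa)-t\leq22d$, so $t\leq C\kappa\ell$, which bounds $\rho_{\lambda,l+1}(x)$. Now (\ref{eq:light}) gives $\osc_\lambda(z,30d)<60\theta_ld$. Since $480\kappa d\leq w/40$, the truncation has no effect on $B(z,30d)$, a ball that contains $Q$ and the points $x\pm4te$. By monotonicity,
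\[
\omega_\lambda(x+4te)-\omega_\lambda(x-4te)\;\geq\;\osc_\lambda(z,t)\;>\;\theta_{l+1}t.
\]
By Lemma \ref{l:flat}(3), $\tau$ is constant on $[x-4te,x+4te]$. This proves (\ref{eq:thin}).

\emph{Step 2: the fixed point.} Let $Z(\omega)$ be the union of $E$ and all the sets $(\psi^\pm_{Q,\lambda,l,o})^{-1}(E\cap Q)$, taken over both signs, all $l$ and $o$, and all $l$-admissible pairs. Fix $P\in\cP$. Admissible cubes that meet $P$ lie in $2P$. For given $l$ and $g$, almost every point lies in at most two admissible cubes, each of which has at most $Cm$ labels. By Lemma \ref{l:cube},
\[
r_P^{-N}|Z(\omega)\cap P|\;\leq\;CmLJ^2r_P^{-N}|E\cap2P|\;\leq\;J^C\exp(-J^{6N}).
\]
For $\sigma=\kappa^{L+2}$, the measure permitted by Proposition \ref{p:cover} is at least $\exp(-CJ^{4N+2}\log J)$, which is larger.

The set-valued map $\omega\mapsto Z(\omega)\cap P$ has closed graph. Indeed, let $\omega^k\to\omega$ and $x_k\to x$, where $x_k\in Z(\omega^k)\cap P$. After passing to a subsequence, either all $x_k$ lie in $E$, or they come from cubes whose diameters tend to $0$, or they come from one fixed choice of $Q,\lambda,l,o$ and sign. In the first two cases $x\in E$. In the third, $x\in Z(\omega)$ by continuity.

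Thus $Z(\omega)\cap P$ is compact. Proposition \ref{p:cover}, rescaled, gives $(\upsilon_i)_{i=1}^m\in\cK_P$ such that
\begin{equation}\label{eq:covers}
\textstyle\sum_i\partial_{e_i}\upsilon_i\geq1\quad\text{almost everywhere in a neighbourhood of }Z(\omega)\cap P.
\end{equation}
For fixed $\omega$, the tuples satisfying (\ref{eq:covers}) form a convex set. For a fixed tuple, the set of $\omega$ satisfying (\ref{eq:covers}) is open, by the closed graph property. A partition of unity on $\cK$ therefore gives a continuous map $f_P:\cK\to\cK_P$ such that $f_P(\omega)$ satisfies (\ref{eq:covers}) for every $\omega$. By the Schauder--Tychonoff theorem, $(f_P)_{P\in\cP}:\cK\to\cK$ has a fixed point. From now on $\omega$ is this point, so (\ref{eq:covers}) holds with $\upsilon_i=\omega_{(P,i)}$, for every $P$.

Set $\hat r=\frac14\rho_{L+1}$ and $\hat Z=Z(\omega)$. If $x\in\hat Z\cap P$ and $t$ is small, then integrating (\ref{eq:covers}) over $B(x,t)$ gives $\osc_{(P,i)}(x,t)\geq t/(Cm)>\kappa t$ for some $i$. Hence $\hat r(x)>0$. Next, let $x$ be any point with $t=\rho_{L+1}(x)>0$. At most $C$ balls $P$ meet $B(x,t)$. For each of them, pick $z\in P\cap B(x,t)$. By (\ref{eq:light}), $\osc_{(P,i)}(z,3t)<6\kappa t$, so $\int_{B(x,t)}\partial_{e_i}\omega_{(P,i)}\leq C\kappa t^N$. By (\ref{eq:covers}),
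\[
|\hat Z\cap B(x,t)|\;\leq\;Cm\kappa t^N\;\leq\;J^{-2N}\hat r(x)^N.
\]
So $\hat Z$ is sparse, as required.

\emph{Step 3: the maps.} For $a=(l,g,o)$, let $\cQ_a$ consist of the maximal cubes $Q\in\mathcal{D}_g$ on which $\rho_l\geq10\diam(Q)$. They cover $\{\rho_l>0\}$, and by maximality $\rho_l\leq22\diam(Q)$ on $Q$. Choose a label $\lambda(Q)$, independent of $o$, that makes the pair $l$-admissible. Glue the maps of Lemma \ref{l:cube} over $Q\in\cQ_a$ to obtain $\psi_a^\pm$ and $\pi_a$, and put
\[
G_a=\bigcup_{Q\in\cQ_a}\{x\in Q^*:\ \rho_{\lambda(Q),l+1}(x)>0\}.
\]
Properties (1)--(3) follow from Lemma \ref{l:cube}, (\ref{eq:thin}) and the definition of $\hat Z$.

To prove (4), fix $x$ and put $s=\hat r(x)$. Call $l$ \emph{critical} if $\rho_{\lambda,l}(x)>s\geq\rho_{\lambda,l+1}(x)$ for some $\lambda$. Each label accounts for at most one critical value, and at most $Cm$ labels are relevant at $x$. Since $|D\psi_a^\pm|\leq2J$, the triples with critical $l$ contribute at most $CmJ/L=C/J$ to the average in (4).

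Let $l$ be non-critical. If $\rho_l(x)=0$, then every $(l,g,o)$ is good at $x$. Otherwise, for each $g$ the point $x$ lies in a cube $Q\in\cQ_a$, with label $\lambda$ say. By (\ref{eq:adm}), $\rho_{\lambda,l}(x)\geq\frac12\rho_l(x)>s$, and therefore $\rho_{\lambda,l+1}(x)>s$. Thus $\rho_{\lambda,l+1}>0$ on $\{x\}\cup B(x,s)$. By (\ref{eq:thin}), $s\leq C\kappa\ell<w/(2J)$ and, for almost every such $x$, $|D\psi_a^\pm(x)|\leq2$. As $\tau$ is $2$-Lipschitz, $a$ is good at $x$ provided that
\[
\dist(x,\partial Q)>2\ell/J\quad\text{and}\quad\dist(\tau(x),\R\setminus I_o)>w/J.
\]
By (\ref{eq:adm}), $\ell$ takes at most two values as $g$ varies, both less than $1$. Since $J$ is odd, the numbers $g/J$ run through all multiples of $\ell/J$ modulo $\ell$. So the first condition fails for at most $C$ values of $g$. For each $g$, the second fails for at most $C$ values of $o$. Hence the non-critical values of $l$ also contribute at most $C/J$.
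\end{proof}

\section{The proof of Theorem \ref{thm:store}}\label{s:store}

We apply Lemmas \ref{l:random} and \ref{l:double} alternately. In the resulting statement, the essential point is that neither $n$ nor the Lipschitz constants of the maps $\Pi_i$ depend on $\gamma$.

\begin{prop}\label{p:iterate}
Given $\delta>0$, there are $n\in\N$ and $\ep>0$ with the following property. Let $H\subseteq2\B$ be measurable, with $|H|\leq\ep$, and let $\gamma>0$. Then there are $C$-Lipschitz maps $\Pi_1,\dots,\Pi_n:\R^N\to\R^N$, equal to the identity outside $3\B$, a set $Z$ with $|Z|<\gamma$, a finite set $\cJ$ and, for each $j\in\cJ$, an index $i(j)\leq n$, a Borel set $\Gamma_j$ and a bi-Lipschitz homeomorphism $\phi_j$ of $\R^N$ with $|\phi_j-\id|\leq1$, such that
\begin{enumerate}
\item on $\Gamma_j$ we have $\Pi_{i(j)}\circ\phi_j=\id$, and $|D\phi_j|\leq2$ almost everywhere;
\item $\av_j\,(1+|D\phi_j(x)|)\ind{\R^N\setminus\Gamma_j}(x)\leq\delta$ for almost every $x$;
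\item $\av_j\,\ind{\Gamma_j}(x)\ind{H}(\phi_j(x))\leq\delta$ for every $x\notin Z$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $H$ is compact. For general $H$, use a compact $H'\subseteq H$ with $|H\setminus H'|$ small, and add $\bigcup_i\Pi_i(H\setminus H')$ to $Z$.

Let $J_k=(2k+q)^2$, $k\geq0$, where $q$ is an odd integer. We take $q$ large, so that $\sum_k1/J_k$ is as small as we need below and $J_k^{-2N}\leq J_{k+1}^{-N-1}$. Choose $n$ with $2^kn\geq J_k^{12N}$ for all $k$. Let $\cJ_k=\{1,\dots,n\}\times\{+,-\}^k$. For $j\in\cJ_k$, let $i(j)$ be its first entry, and let $j\pm\in\cJ_{k+1}$ be its two successors.

\emph{Step 1: avoiding $H$.} We construct gauges $r_k$, sets $Z_k\subseteq W_k=\{r_k>0\}$ that are $J_k^{-N-1}$-sparse for $r_k$, and homeomorphisms $\Phi_j$, $j\in\cJ_k$, such that
\begin{equation}\label{eq:avoid}
\av_{j\in\cJ_k}\ind{H}(\Phi_j(x))\;\leq\;C\sum_{l<k}1/J_l,\qquad x\notin Z_k.
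\end{equation}
Start with $r_0(x)=\min\{1,(3-|x|)_+\}$, $Z_0=H$ and $\Phi_j=\id$. The set $Z_0$ is sparse if $\ep$ is small enough.

At stage $k$, let $J=J_k$ and let $\cA$ be as in Lemma \ref{l:double}. Choose a map $j\mapsto a(j)$ from $\cJ_k$ to $\cA$ whose fibres have sizes within a factor $2$ of $\#\cJ_k/\#\cA$. Apply Lemma \ref{l:random} to $r_k$, $Z_k$ and the sets $\Phi_j^{-1}(H)$, obtaining maps $\zeta_j$ and a set $E$. Then apply Lemma \ref{l:double} to $E$. Put
\[
r_{k+1}=\hat r,\qquad Z_{k+1}=\hat Z,\qquad\Phi_{j\pm}=\Phi_j\circ\zeta_j\circ\psi^\pm_{a(j)}.
\]
Nothing changes outside $W_k$. If $x\in W_k\setminus Z_{k+1}$, then for each sign Lemma \ref{l:random} applies to the points $x_a=\psi_a^\pm(x)$. So (\ref{eq:avoid}) holds at stage $k+1$. Since $W_k\subseteq W_0$, sparseness gives $|Z_k|\leq CJ_k^{-N-1}\to0$.

\emph{Step 2: the maps $\phi_j$ and $\Pi_i$.} To prevent distortion from accumulating, we modify each map only on an open set $A_j$ where it is still nearly isometric. Let $K_k=\prod_{l<k}(1+C_2/J_l)$, where $C_2$ is sufficiently large in terms of $N$. We may assume that $K_k\leq2$. We construct bi-Lipschitz homeomorphisms $\phi_j$ and open sets $A_j\subseteq W_k$, $j\in\cJ_k$, and maps $\Pi_i^k$, such that
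\begin{itemize}
\item[(a)] for each $i$, the sets $\phi_j(A_j)$ with $i(j)=i$ are disjoint, and $\Pi_i^k=\phi_j^{-1}$ on $\phi_j(A_j)$;
\item[(b)] $|D\phi_j|\leq K_k$ and $|(D\phi_j)^{-1}|\leq K_k$ almost everywhere in $A_j$.
\end{itemize}
At stage $0$, all maps are the identity and $A_j=W_0$.

Let $j\in\cJ_k$ and $a=a(j)$. Obtain $\tilde\zeta_j$ from $\zeta_j$ by keeping only the terms of (\ref{eq:zeta}) with $2P\subseteq A_j$. Let $\tilde\psi_j^\pm$ and $\tilde\pi_j$ agree with $\psi_a^\pm$ and $\pi_a$ on the cubes of $\cQ_a$ contained in $A_j$, and with the identity elsewhere. All these maps are the identity outside $A_j$, so the homeomorphisms among them preserve $A_j$. Define
\[
\phi_{j\pm}=\phi_j\circ\tilde\zeta_j\circ\tilde\psi_j^\pm,\qquad A_{j\pm}=W_{k+1}\cap G_a\cap\bigcup\{\intr(Q):Q\in\cQ_a,\ Q\subseteq A_j\},
\]
and
\[
\Pi_i^{k+1}\;=\;\Pi_i^k+\sum_{j\in\cJ_k,\ i(j)=i}\big(\tilde\pi_j\circ\tilde\zeta_j^{-1}-\id\big)\circ\phi_j^{-1}.
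\]
Thus $\Pi_i^{k+1}$ is Lipschitz, equals $\tilde\pi_j\circ\tilde\zeta_j^{-1}\circ\phi_j^{-1}$ on $\phi_j(A_j)$ when $i(j)=i$, and equals $\Pi_i^k$ elsewhere. Lemma \ref{l:double}(2) gives (a) and (b) at stage $k+1$. On $\phi_j(A_j)$, the derivative of $\Pi_i^{k+1}$ is bounded by $2\Lip(\tilde\pi_j\circ\tilde\zeta_j^{-1})\leq C$, whatever happened at earlier stages. Hence $\Lip(\Pi_i^k)\leq C$ for all $k$. Also, $\Pi_i^k$ is the identity outside $3\B$, and $|\phi_j-\id|\leq C\sum_l1/J_l\leq1$.

\emph{Step 3: the sets $\Gamma_j$.} Let $\Gamma_j=\R^N$ at stage $0$, and let $\Gamma_{j\pm}$ be the set of $x\in\Gamma_j$ at which $a(j)$ is good. We claim that, for $j\in\cJ_k$ and $x\in\Gamma_j$,
\begin{equation}\label{eq:good}
B(x,r_k(x))\subseteq A_j,\qquad\phi_j=\Phi_j\text{ on }\{x\}\cup B(x,r_k(x)),\qquad\Pi^k_{i(j)}(\phi_j(x))=x.
\end{equation}
This is clear for $k=0$. Assume it for $j$, let $x\in\Gamma_{j\pm}$, and put $i=i(j)$ and $a=a(j)$.

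If $x\notin W_k$, then $\phi_{j\pm}(x)=\phi_j(x)$ and $\Phi_{j\pm}(x)=\Phi_j(x)$. By (a), $\Pi_i^{k+1}$ differs from $\Pi_i^k$ only at points that $\Pi_i^k$ sends into $W_k$, and $\phi_j(x)$ is not one of them. So (\ref{eq:good}) persists.

If $x\in W_k$, then every cube of $\cQ_a$ and every ball $2P$ that meets $B(x,\frac12r_k(x))$ lies in $B(x,r_k(x))\subseteq A_j$. So the maps with and without tildes agree on $B(x,\frac12r_k(x))$. Moreover, $\psi_a^\pm$ sends $\{x\}\cup B(x,r_{k+1}(x))$ into this ball, which $\zeta_j$ sends into $B(x,r_k(x))$. This gives the second part of (\ref{eq:good}) for $j\pm$. Because $a$ is good at $x$, we also have $B(x,r_{k+1}(x))\subseteq A_{j\pm}$ and $\Pi_i^{k+1}(\phi_{j\pm}(x))=\pi_a(\psi_a^\pm(x))=x$. The claim follows.

Finally, let $c_j=0$ on $\Gamma_j$ and $c_j=\max\{2,|D\phi_j|\}$ elsewhere. We show inductively that, almost everywhere, $|D\phi_j|\leq2$ on $\Gamma_j$ and
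\begin{equation}\label{eq:cost}
c_{j\pm}(x)\;\leq\;\begin{cases}c_j(x)&\text{if $a(j)$ is good at $x$,}\\ c_j(x)+C\big(1+|D\psi^\pm_{a(j)}(x)|\big)&\text{otherwise.}\end{cases}
\end{equation}
Outside $A_j$ we have $D\phi_{j\pm}=D\phi_j$ almost everywhere. There $\Gamma_{j\pm}$ coincides with $\Gamma_j$, because $\Gamma_j\setminus A_j$ misses $W_k$ by (\ref{eq:good}), and every $a$ is good outside $W_k$. In $A_j$, (b) gives $|D\phi_{j\pm}|\leq K_k(1+C/J_k)|D\tilde\psi_j^\pm|$, and $D\tilde\psi_j^\pm$ equals $D\psi^\pm_{a(j)}$ or $I$. Where $a(j)$ is good, this bound is at most $K_{k+1}\leq2$. Both assertions follow.

By (\ref{eq:cost}) and Lemma \ref{l:double}(4), $\av_{j\in\cJ_k}c_j\leq C\sum_l1/J_l$ almost everywhere. Choose $k$ with $|Z_k|<\gamma$, and take $\cJ=\cJ_k$, $Z=Z_k$ and $\Pi_i=\Pi_i^k$. We have proved (1) and (2), and (3) follows from (\ref{eq:avoid}) and (\ref{eq:good}).
\end{proof}

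The exceptional set $Z$ is now removed by compactness.

\begin{proof}[Proof of Theorem \ref{thm:store}]
It suffices to prove the theorem with $C\delta$ in place of $\delta$. Take $n$ and $\ep$ from Proposition \ref{p:iterate}, and choose distinct non-zero density points $x_1,\dots,x_n\in A$. Fix $s>0$ so small that the balls $x_i+3s\B$ are disjoint subsets of $O\setminus\{0\}$, and
\[
H=\{y\in2\B:\ x_i+sy\notin A\text{ for some }i\}
\]
has measure at most $\ep$. Apply the proposition along a sequence $\gamma\to0$, and mark the dependence on $\gamma$ by a superscript. Extend each $g\in\Lipz{\B}$ to $\R^N$ by composing it with the nearest point map onto $\B$. Define
\[
U^\gamma g(x_i+sy)=s\min\{1,3-|y|\}\,g(\Pi_i^\gamma(y)),\qquad y\in3\B,\ 1\leq i\leq n,
\]
and $U^\gamma g=0$ elsewhere. Then $\n{U^\gamma}\leq C$. For $f\in\Lipz{\R^N}$, define
\[
V^\gamma f(x)=s^{-1}\av_{j\in\cJ^\gamma}\Big(f\big(x_{i(j)}+s\phi_j^\gamma(x)\big)-f\big(x_{i(j)}+s\phi_j^\gamma(0)\big)\Big),\qquad x\in\B.
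\]
The maps $\phi_j^\gamma$ are bi-Lipschitz and send $\B$ into $2\B$, so the chain rule applies almost everywhere. Parts (1) and (2) of the proposition give $\n{V^\gamma}\leq2+\delta$ and $\n{V^\gamma U^\gamma-I}\leq C\delta$. Together with (3), they also give
\begin{equation}\label{eq:offZ}
|\nabla V^\gamma f|\;\leq\;2\n{\nabla f}_{L_\infty(A)}+3\delta\Lip(f)\quad\text{almost everywhere in }\B\setminus Z^\gamma.
\end{equation}

Let $K=\bigcup_i(x_i+2s\B)$. We have $\sup|V^\gamma f|\leq2s^{-1}\sup_K|f|$, and $C(K)$ is separable. By the Arzel\`a--Ascoli theorem and a diagonal argument, we may assume that each $\Pi_i^\gamma$ converges uniformly, and that $V^\gamma f$ converges uniformly for every $f$. Let $Ug$ and $Vf$ be the uniform limits of $U^\gamma g$ and $V^\gamma f$. Both operators are continuous for uniform convergence on compact sets, so they are dual operators. Also $V^\gamma U^\gamma g\to VUg$ uniformly, whence $\n{VU-I}\leq C\delta$. The gradients $\nabla V^\gamma f$ are uniformly bounded and converge weak$^*$ to $\nabla Vf$, while $|Z^\gamma|\to0$. So $\nabla Vf$ satisfies the bound in (\ref{eq:offZ}) almost everywhere in $\B$.
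\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:onto}]
Take $n$ and $\ep$ from Proposition \ref{p:iterate}, with $\delta=\frac14$. After passing to a compact subset and rescaling about a density point, we may assume that our set $A$ is compact and that $H=2\B\setminus A$ has measure at most $\ep$. For almost every $x\in\B\setminus Z^\gamma$ there is $j$ with $x\in\Gamma_j^\gamma$ and $\phi_j^\gamma(x)\in A$, so $x\in\bigcup_i\Pi_i^\gamma(A)$. Let $\gamma\to0$ along a sequence for which each $\Pi_i^\gamma$ has a uniform limit $\Pi_i$. Then $\B\subseteq\bigcup_{i=1}^n\Pi_i(A)$, so one of these compact sets contains a ball. Compose the corresponding $\Pi_i$ with the nearest point map onto this ball, and rescale.
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:primary}}\label{s:main}

By Kaufmann's results \cite{k}, $\free{\R^N}$ is isomorphic both to $\free{\B}$ and to its own $\ell_1$-sum. So Pe\l czy\'nski's decomposition method gives the following criterion.
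\begin{itemize}
\item[($*$)] If $X$ is a complemented subspace of $\free{\R^N}$, and the identity of $\free{\B}$ factors through $X$, then $X$ is isomorphic to $\free{\R^N}$.
\end{itemize}

We also need to represent operators by kernels, in the manner of Kalton's treatment of operators on $L_1$ \cite{ka}. Let $S$ be a dual operator on $\Lipz{\R^N}$. Since $L_\infty$ is injective, the map $\nabla g\mapsto\nabla Sg$, $g\in C^1_c(\R^N)$, extends to a bounded operator from $C_0(\R^N;\R^N)$ to $L_\infty(\R^N;\R^N)$. The domain is separable, so there is a bounded, weak$^*$-measurable family $(K_x)$ of measures, with values in the $N\times N$ matrices, such that for each $g\in C^1_c(\R^N)$,
\begin{equation}\label{eq:kernel}
\nabla Sg(x)=\int K_x(dy)\,\nabla g(y)\quad\text{for almost every }x.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $0\in M$. Suppose that $|M|>0$. Let $R$ be the restriction operator from $\Lipz{\R^N}$ to $\Lipz{M}$, and let $E$ be a dual extension operator. Apply Theorem \ref{thm:store} with $A=M$. The function $f-ERf$ vanishes on $M$, so its gradient vanishes almost everywhere in $M$. By (\ref{eq:store}),
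\[
\n{VERU-I}\;\leq\;\delta+\delta(1+\n{E})C_0,
\]
which is less than $1$ for small $\delta$. Passing to preduals, we see that the identity of $\free{\B}$ factors through $\free{M}$. Now ($*$) gives (2). Clearly (2) implies (3).

For the last implication we use an oscillation argument in the style of compensated compactness \cite{t}. Suppose that $|M|=0$ and that $T$ is an isomorphic embedding of $\free{\R^N}$ into $\free{M}\subseteq\free{\R^N}$. Then $S=T^*$ annihilates functions that vanish on $M$. Let $B=B(0,1)$. On $B\times\R^N$, write $K_x(dy)\,dx=k(x,y)\,d\mu$, where $\mu$ is a finite positive measure and $k$ is a bounded matrix-valued function.

We begin with an observation. Let $g_j\in C^1(\R^N)$ have uniformly bounded gradients and tend to $0$ locally uniformly. Let $c_j$ be smooth, with $|c_j|\leq1$, and let $w$ be a weak$^*$ limit of $c_j(x)\nabla g_j(y)$ in $L_\infty(\mu;\R^N)$. By (\ref{eq:kernel}), for $a\in C_c^\infty(B)$, $b\in C_c^\infty(\R^N)$ and $v\in\R^N$,
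\[
\int a(x)b(y)\,v\cdot kw\,d\mu\;=\;\lim_j\int a\,c_j\,\partial_vS(bg_j)\,dx.
\]
Taking $b$ supported outside $M$ shows that $kw=0$ $\mu$-almost everywhere outside $B\times M$. Moreover, $S(bg_j)\to0$ uniformly on $B$, as $S$ is a dual operator. So if $\partial_vc_j=0$ for all $j$, then integration by parts shows that $v\cdot kw=0$ $\mu$-almost everywhere.

Apply Proposition \ref{p:cover}, with $\eta=\frac12$ and $\sigma\to0$, to a compact subset $M'$ of $M$, and mollify the resulting functions. The observation, with $c_j=1$, yields $w_1,\dots,w_m$ such that $kw_i=0$ and $\sum_ie_i\cdot w_i\geq1$ $\mu$-almost everywhere in $B\times M'$. Thus $k$ is singular $\mu$-almost everywhere in $B\times M$.

Now fix a unit vector $\xi$, let $c_j(x)=\cos(j\xi\cdot x)$, and define $u_j\in\free{\R^N}$ by $\langle f,u_j\rangle=\int_Bc_j\partial_\xi f$. This sequence is weakly null by the Riemann--Lebesgue lemma. Testing with $j^{-1}\sin(j\xi\cdot x)$ shows that its norms are bounded below. By truncation and mollification, there are $f_j\in C_c^1(\R^N)$ with uniformly bounded gradients, $f_j(0)=0$ and $\langle f_j,Tu_j\rangle\geq1$. Pass to a subsequence along which $f_j$ converges locally uniformly. Let $g_j=f_j-f_{i_j}$, where $i_j\to\infty$ along this subsequence so slowly that $\langle f_{i_j},Tu_j\rangle\to0$. After a further extraction, the observation applies. It shows that $kw$ is a multiple of $\xi$ and vanishes outside $B\times M$, while
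\[
\int\xi\cdot kw\,d\mu\;=\;\lim_j\langle g_j,Tu_j\rangle\;\geq\;1.
\]
So, for every $\xi$, the set of $(x,y)\in B\times M$ at which $\xi$ lies in the range of $k(x,y)$ has positive $\mu$-measure. The range of a singular matrix meets the unit sphere in a null set, so this contradicts Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primary}]
Let $(K_x)$ represent $S=T^*$ as in (\ref{eq:kernel}). By the theorems of Lusin and Egorov, there is a compact set $A_0$ of positive measure on which $x\mapsto K_x(\{x\})$ is continuous, and on which $|K_x|(B(x,\rho)\setminus\{x\})\to0$ uniformly as $\rho\to0$. Let $x_0$ be a density point of $A_0$ and put $D=K_{x_0}(\{x_0\})$. Given $\delta>0$, we have, for all small $\rho$,
\begin{equation}\label{eq:diag}
|\nabla Sg-D\nabla g|\;\leq\;\delta\Lip(g)\quad\text{almost everywhere in }A_0\cap B(x_0,\rho),
\end{equation}
whenever $g\in C_c^1(B(x_0,\rho))$. By mollification and weak$^*$ continuity, this extends to all Lipschitz $g$ with compact support in that ball.

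The matrix $D$ is scalar. To see this, fix $h\in C_c^\infty(B(0,1))$ and apply (\ref{eq:diag}) to $g_\rho(x)=\rho h((x-x_0)/\rho)$. As $\rho\to0$, the bounded gradient fields $y\mapsto\nabla Sg_\rho(x_0+\rho y)$ converge to $D\nabla h$ in measure on $B(0,1)$. So $D\nabla h$ is curl-free. Taking $h(y)=(\xi\cdot y)^2$ near $0$ shows that $D\xi$ is a multiple of $\xi$ for every $\xi$. Thus $D=dI$ for some $d\in\R$.

If $T$ is replaced by $I-T$, then (\ref{eq:diag}) holds with $1-d$ in place of $d$. So we may assume that $|d|\geq\frac12$. Apply Theorem \ref{thm:store} with $O=B(x_0,\rho)$ and $A=A_0\cap O$. By (\ref{eq:store}) and (\ref{eq:diag}),
\[
\n{VSU-dI}\;\leq\;\n{V(S-dI)U}+|d|\delta\;\leq\;\big(2+\n{S}+|d|\big)C_0\delta+|d|\delta.
\]
For small $\delta$, the operator $VSU$ is therefore invertible. Passing to preduals, the identity of $\free{\B}$, and hence that of $\free{\R^N}$, factors through $T$. If $T$ is a projection, then ($*$) shows that its range is isomorphic to $\free{\R^N}$.
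\end{proof}

\end{document}
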